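# The fourth moment of Hecke L-functions in short families over any number field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We bound the fourth moment of Hecke L-functions over unions of short families, over any number field and uniformly in all local conductors. This proves a conjecture of Nelson. It also gives a twelfth moment bound over any number field and a bound for the fourth moment of the Dedekind zeta-function.

## 1. Introduction

Let $F$ be a number field of degree $n$ with adele ring $\mathbb A$. Let $|\cdot|_v$ be the normalized absolute value, so the square of the usual one at a complex place. The unitary characters $\omega$ of $\mathbb A^\times/F^\times$ form countably many lines $\{\omega|\cdot|^{it}\}$, and we put $d\omega=dt$ on each line.

At a finite place, $C(\omega_v)$ is the norm of the conductor. At an archimedean place, define $\lambda(\omega_v)\in F_v$ by $\omega_v(e^z)=e^{i\operatorname{Re}(\lambda(\omega_v)z)}$ for $z\in F_v$, and put $C(\omega_v)=1+|\lambda(\omega_v)|_v$.

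A *scale* is a family $\mathbf B=(B_v)$ of numbers $B_v\ge1$ in the value groups, almost all equal to 1. We write $B=\prod_vB_v$. For a unitary character $\chi$ of $\mathbb A^\times$, let
$$\mathcal F(\chi,\mathbf B)=\{\omega:\ C(\omega_v/\chi_v)\le B_v\text{ for all }v\}.$$

### Previous results

Bruggeman and Motohashi [BM, Theorem 14.1] expressed the fourth moment of $\zeta_{\mathbb Q(i)}$ as a cubic moment of automorphic L-functions. They derived no upper bound from this identity. Nelson [N] and Wu [W] obtained such identities for the family of all Hecke characters of any number field. Nelson also formulated the estimate that the identity, used in the direction of [BM], ought to give.

**Conjecture** ([N, §1.5]). If $B_v\ge C(\chi_v)^{2/3}$ for all $v$, then
$$\int_{\mathcal F(\chi,\mathbf B)}|L(\tfrac12,\omega)|^4\,d\omega\ll_{F,\varepsilon}B^{1+\varepsilon}.$$

The best estimates known to me are the following.

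* Over $\mathbb Q$, Iwaniec [I] proved the archimedean case, together with a version for several intervals. Petrow and Young [PY, Theorem 1.4] proved the case of cosets of Dirichlet characters. Hybrid results for a full character group or a single character are in [J] and [K].
* Over other fields, Sarnak [S] (for $\mathbb Q(i)$) and Duke [D] proved the Lindelöf bound on average for the long family in which every archimedean parameter ranges over $[-T,T]$.
* Twelfth moment bounds over $\mathbb Q$ are due to Heath-Brown [H1], Meurman [M], Milićević and White [MW], and Nunes [Nu]. Recently [FP] and [MZ] saved further small powers in the pure $t$-aspect and the pure depth aspect.

### New results

Put $L^*(\omega)=\max_{|u|\le1}|L(\frac12+iu,\omega)|$.

**Theorem 1.** *Let $\mathbf B,\mathbf Q$ be scales with $B_v\le Q_v\le B_v^2$ for all $v$. Let $\chi_1,\dots,\chi_K$ be unitary characters of $\mathbb A^\times$ with $C(\chi_{j,v})\le Q_v$ for all $j,v$. Then*
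$$\int_{\bigcup_j\mathcal F(\chi_j,\mathbf B)}L^*(\omega)^4\,d\omega\ll_{F,\varepsilon}Q^\varepsilon\big(KB+K^{1/2}QB^{-1/2}\big).$$

**Corollary 2.** *Nelson's conjecture holds over every number field.*

**Corollary 3.** *Let $\mathbf Q$ be a scale, and let $P$ be the product of the norms of the finite places with $Q_v>1$. Then*
$$\int_{\mathcal F(1,\mathbf Q)}|L(\tfrac12,\omega)|^{12}\,d\omega\ll_{F,\varepsilon}PQ^{2+\varepsilon}.$$

**Corollary 4.** *For $T\ge1$ we have $\int_0^T|\zeta_F(\frac12+it)|^4dt\ll_{F,\varepsilon}T^{2n^2/(3n-1)+\varepsilon}$.*

For $F=\mathbb Q(i)$ and the functions $\zeta_F(s,p)=\frac14\sum_{m\ne0}(m/|m|)^{4p}|m|^{-2s}$ of [BM], Corollaries 2 and 3 give
$$\sum_{|p-p_0|\le G}\int_{t_0-G}^{t_0+G}|\zeta_F(\tfrac12+it,p)|^4dt\ll G^{2+\varepsilon}\qquad\text{if }G\ge(1+|t_0|+|p_0|)^{2/3},$$
$$\sum_{|p|\le T}\int_{-T}^T|\zeta_F(\tfrac12+it,p)|^{12}dt\ll T^{4+\varepsilon}.$$
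Sarnak's theorem gives the first bound for $G\gg|t_0|+|p_0|$. Over $\mathbb Q$, Corollary 3 gives
$$\sum_{\chi\bmod q}\int_{-T}^T|L(\tfrac12+it,\chi)|^{12}dt\ll\operatorname{rad}(q)\,(qT)^{2+\varepsilon},$$
where Meurman's bound is $q\,(qT)^{2+\varepsilon}$.

The exponent in Corollary 4 is $2n/3+2/9+O(1/n)$. For $n\ge2$ it is smaller than the exponent $\min(5n/6,\,2n/3+1)$ given by the Weyl bound [H2] and the mean value theorem. When $\zeta_F$ factors into L-functions of low degree, as for quadratic fields, other methods can give more than Corollary 4.

All these results are upper bounds. We do not prove an asymptotic formula.

### Method

We use no spectral theory. Gallagher's device [G] turns the fourth moment into the mean square of a theta series along some torus orbits in $GL_2(F)\backslash GL_2(\mathbb A)$. Cauchy's inequality separates this into an $L^4$ bound (§4) and a lattice point count (§5).

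This follows the pattern of the two spacing problems of Bombieri and Iwaniec [BI], and is in the spirit of Jutila's non-spectral approach [J] to Iwaniec's theorem. The use of torus orbits goes back to [S]. To obtain uniformity at the finite places we use a multiplicity argument of the kind found in [SX].

## 2. Conventions and a counting lemma

Let $S$ consist of the archimedean places and the set $S_f$ of finite places with $Q_v>1$. At a finite place, $\varpi_v$ is a uniformizer, $\mathfrak p_v=\varpi_v\mathcal O_v$, and $q_v=\mathrm N\mathfrak p_v$. Haar measures give $\mathcal O_v$ and $GL_2(\mathcal O_v)$ mass 1. For an idele or an element of $F_S=\prod_{v\in S}F_v$, we write $|x|=\prod_v|x|_v$.

Let $\psi=\prod_{v\in S}\psi_v$. Here $\psi_v(x)=e^{i\operatorname{Re}x}$ for $v\mid\infty$, and for finite $v$ the additive character $\psi_v$ is trivial on $\mathcal O_v$ but not on $\mathfrak p_v^{-1}$. We put
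$$Y=Y_\infty\times\prod_{v\in S_f}\mathcal O_v^\times,$$
where $Y_\infty\subset F_\infty^\times$ is a fixed, sufficiently large product of compact sets.

Implied constants depend only on $F$, $\varepsilon$ and objects called fixed. We use two further symbols.

* $A\lessapprox A'$ means $A\ll Q^{O(\varepsilon)}A'$. By the divisor bound, $c^{|S|}\lessapprox1$ for fixed $c$.
* For $x,y\in F_S$, the relation $x\preceq y$ means $|x|_v\le|y|_v$ for $v\in S_f$ and $|x|_v\ll|y|_v$ for $v\mid\infty$.

A *box of volume $V$* is a product of balls $|x-x_v|_v\le\ell_v$ with $\prod\ell_v=V$.

**Lemma 5.** *Let $\Sigma\subset S$ contain the archimedean places. Suppose distinct points of $Z\subset F_\Sigma$ satisfy $|z-z'|\ge\delta$.*

*(a) A box of volume $V$ contains $O(1+V/\delta)$ points of $Z$. This remains true if the finite factors are replaced by ultrametric spaces.*

*(b) For a box centred at $0$ of volume $V\ll Q^{O(1)}$, the sum of $|z|^{-1}$ over the points of $Z$ in the box with $|z|\ge1$ is $\lessapprox1+1/\delta$.*

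*Proof.* For (a), subdivide one archimedean ball into $O(1+V/\delta)$ pieces, so that each resulting box contains at most one point.

For (b), classify the points by the integers $e_v\ge0$ with $2^{-e_v-1}\ell_v<|z|_v\le2^{-e_v}\ell_v$. A nonempty class has $V_e:=2^{-\sum e_v}V\ge1$. By (a) it contributes $\ll2^{|S|}V_e^{-1}(1+V_e/\delta)\lessapprox1+1/\delta$. The number of such classes is at most $\sum_eV_e^\varepsilon=V^\varepsilon(1-2^{-\varepsilon})^{-|\Sigma|}\lessapprox1$. ∎

## 3. Reduction to a theta series

Consider the following data.

* Elements $r,\beta\in F_S^\times$ with $R_v:=|r|_v\ge1$, $\beta\preceq1/r$ and $|\beta|^{-1}\le Q$. Put $R=|r|$.
* Points $\eta_1,\dots,\eta_K\in Y$ such that, for each $\rho\in F_S$, only $O(1)$ of them satisfy $\eta_j-\rho\preceq1/r$.
* An idele $\alpha$. Put $H=|\alpha|^2|\beta|$.

For $y\in Y$ let
$$g_{j,y}=\alpha\begin{pmatrix}\beta y/\eta_j&y\\0&1\end{pmatrix}\in GL_2(\mathbb A),$$
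where the matrix is the identity outside $S$. Then $|\det g_{j,y}|\asymp H$.

Let $\Sigma$ consist of the archimedean places and the finite places with $R_v>1$. Let $W$ be smooth and supported in a fixed compact subset of $F_\infty\times F_\infty^\times$. For a column vector $\mathbf u\in\mathbb A^2$ put
$$f_W(\mathbf u)=W(\mathbf u_\infty)\prod_{v\in\Sigma}\psi_v(ru_1/u_2)\prod_{v\in\Sigma\cap S_f}1_{\mathcal O_v\times\mathcal O_v^\times}(\mathbf u_v)\prod_{v\notin\Sigma}1_{\mathcal O_v^2\setminus\varpi_v\mathcal O_v^2}(\mathbf u_v),$$
$$\Theta_W(g)=\sum_{\mathbf m\in F^2}f_W(g^{-1}\mathbf m).$$

**Proposition 6.** *Suppose the functions $W_{j,y}$ have bounded derivatives up to a sufficiently large fixed order. Then*
$$\sum_{j=1}^K\int_Y|\Theta_{W_{j,y}}(g_{j,y})|^2dy\lessapprox H(1+H/R)^2\big(K+K^{1/2}R|\beta|^{1/2}\big).$$

We prove this in §§4–6. First we deduce Theorem 1 from it.

**Step 1: linearization.** Choose $\beta$ with $|\beta|_v=1/B_v$. Let $\omega$ satisfy $C(\omega_v)\le Q_v$ at the finite places. For $v\in S_f$ we have $B_v>1$ and $Q_v\le B_v^2$, so
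$$\omega_v(1+\beta z)=\psi_v(\xi_v(\omega)z)\qquad(z\in\mathcal O_v)$$
for a unique $\xi_v(\omega)\in F_v/\mathcal O_v$. For $v\mid\infty$ put $\xi_v(\omega)=\beta_v\lambda(\omega_v)$.

Round $\xi(\chi_j)$ to a point $\xi_j\in F_S$ as follows. At archimedean places take a nearest nonzero rational or Gaussian integer. At finite places use a fixed set of representatives of $F_v/\mathcal O_v$, with the zero class represented by 1. Then
$$1\le|\xi_j|_v\ll Q_v/B_v\le B_v,$$
with implied constant 1 at finite places.

Discard repetitions among the $\xi_j$. The domain of integration is covered by the sets
$$\mathcal C_j=\{\omega:\ C(\omega_v)\le Q_v\text{ for finite }v,\ \ \xi(\omega)-\xi_j\preceq1\}.$$

Split the indices into $\lessapprox1$ classes according to the sizes $|\xi_j|_v$, taken dyadically at infinity. It suffices to treat one class. In it we can write $\xi_j=r\eta_j$, with $r,\eta_j$ as in the data above and $R\ll Q/B$. Every $\omega\in\mathcal C_j$ has $\prod_vC(\omega_v)\ll RB$.

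**Step 2: Dirichlet polynomials.** Fix $U\in C_c^\infty(\frac12,2)$ with $\sum_{N=1,2,4,\dots}U(x/N)=1$ for $x\ge1$. Put $U_t(x)=U(x)x^{-1/2-\varepsilon-it}$ and
$$D_{N,t}(\omega)=\sum_{(\mathfrak n,S_f)=1}\omega(\mathfrak n)U_t(\mathrm N\mathfrak n/N).$$
For $\omega\in\mathcal C_j$ and $|u|\le1$, the approximate functional equation [IK, Theorem 5.3] gives
$$|L(\tfrac12+iu,\omega)|\ll1+\Big|\int_{(2)}L(\tfrac12+iu+s,\omega)\,\mathfrak g(s)e^{s^2}\frac{ds}s\Big|.$$
Here $\mathfrak g$, the usual quotient of conductor and gamma factors, is holomorphic for $\operatorname{Re}s>0$. On each fixed vertical line there it is $\ll(RB)^{\operatorname{Re}s/2}e^{O(|s|)}$.

Take out the Euler factors at $S_f$, which are $\lessapprox1$, and insert the dyadic partition. Move the contour to $\operatorname{Re}s=\varepsilon$ when $N\le(RB)^{1/2}Q^\varepsilon$, and far to the right otherwise. Since $D_{1,t}=1$, Hölder's inequality gives
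$$L^*(\omega)^4\lessapprox\sum_{N\le(RB)^{1/2}Q^\varepsilon}N^{-2}\int_{\mathbb R}|D_{N,t}(\omega)|^4e^{-|t|}dt.$$

As $RB^{1/2}\ll QB^{-1/2}$, it suffices to prove, for $D=D_{N,t}$,
$$\sum_j\int_{\mathcal C_j}|D(\omega)|^4d\omega\lessapprox N^2B\big(K+K^{1/2}RB^{-1/2}\big)\tag{1}$$
with polynomial dependence on $t$. We shall use only a fixed number of derivatives of $U_t$, so we suppress $t$.

**Step 3: from ideals to elements.** We may restrict $D$ to one ideal class, say $\mathfrak n=m\mathfrak a^{-1}$ with $m\in\mathfrak a$. Let $\alpha_0$ be an idele whose finite part generates $\mathfrak a$ and whose archimedean components all equal $(N\cdot\mathrm N\mathfrak a)^{1/n}$. Thus $|\alpha_0|=N$.

By Dirichlet's unit theorem there is a fixed smooth $U_0$ on $F_\infty^\times$, compactly supported modulo positive scalars, whose translates by $\mathcal O^\times$ sum to 1. Put $w(x)=U_0(x)U_t(|x|)$ and
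$$\Phi=w\otimes\bigotimes_{v\in S_f}1_{\mathcal O_v^\times}\otimes\bigotimes_{v\notin S}1_{\mathcal O_v}.$$
Since $\omega$ is trivial on $F^\times$,
$$|D(\omega)|^2=\sum_{m_1,m_2\in F^\times}\overline{\Phi(m_1/\alpha_0)}\,\Phi(m_2/\alpha_0)\,\omega_S(m_1/m_2).$$

**Step 4: Plancherel.** Let $\kappa=\kappa_\infty\otimes\bigotimes_{v\in S_f}1_{\mathcal O_v}$, where $\kappa_\infty\ge0$ is a fixed bump function supported sufficiently near 0. Define
$$\phi_j(y)=\sum_{m_1,m_2}\overline{\Phi(m_1/\alpha_0)}\,\Phi(m_2/\alpha_0)\,\kappa(z)\psi(\xi_jz),\qquad\text{where }\ \frac{m_1}{m_2}=y(1+\beta z).$$
This function is supported in $Y$, and
$$\int\phi_j(y)\omega_S(y)\frac{dy}{|y|}=\frac{|D(\omega)|^2}B\int\kappa(z)\psi(\xi_jz)\overline{\omega_S(1+\beta z)}\frac{dz}{|1+\beta z|}.$$

Let $\omega\in\mathcal C_j$. The finite factors of the last integral equal 1. At an archimedean place the phase is $\operatorname{Re}(\xi_jz-\lambda\log(1+\beta z))=O(z)$, because $\xi_j-\lambda\beta$ and $\lambda\beta^2$ are bounded. So the last integral has modulus $\gg1$.

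Extend $\phi_j$ by $1_{\mathcal O_v^\times}$ outside $S$. Its support lies in a fixed compact set of ideles, so its periodization under $F^\times$ has $O(1)$ nonzero terms at each point. Plancherel's theorem on $\mathbb A^\times/F^\times$ now gives
$$\int_{\mathcal C_j}|D(\omega)|^4d\omega\ll B^2\int_Y|\phi_j(y)|^2dy.\tag{2}$$

**Step 5: primitive vectors.** Take $\alpha=\alpha_0$ and $\mathbf u=g_{j,y}^{-1}\mathbf m$. At the places of $S$ we have $u_2=m_2/\alpha_0$ and $\xi_jz=ru_1/u_2$. The summand of $\phi_j(y)$ is therefore
$$W_{j,y}(\mathbf u_\infty)\,\psi(ru_1/u_2)\prod_{v\in S_f}1_{\mathcal O_v\times\mathcal O_v^\times}(\mathbf u_v)\prod_{v\notin S}1_{\mathcal O_v^2}(\mathbf u_v),$$
where
$$W_{j,y}(\mathbf u)=\overline{w(yu_2+y\beta u_1/\eta_j)}\,w(u_2)\,\kappa_\infty\big(u_1/(\eta_ju_2)\big).$$
These weights have bounded derivatives and support in a fixed compact set.

At $v\in S\setminus\Sigma$ the factor $\psi_v$ equals 1, and we write $1_{\mathcal O_v\times\mathcal O_v^\times}=1_{\mathcal O_v^2}-1_{\mathcal O_v\times\mathfrak p_v}$. Then, at every $v\notin\Sigma$, we sort the nonzero vectors of each lattice by their exact divisibility by $\varpi_v$. This gives
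$$\phi_j(y)=\sum_{\mathfrak e}\mu(\mathfrak e)\sum_{\mathfrak d}\Theta_{W_{j,y}}\big(g_{j,y}\,\varpi_{\mathfrak d}\operatorname{diag}(1,\varpi_{\mathfrak e})\big).$$
Here $\mathfrak e$ is squarefree and supported in $S\setminus\Sigma$, the ideal $\mathfrak d$ is coprime to $\Sigma$, and $\varpi_{\mathfrak d},\varpi_{\mathfrak e}$ are the corresponding products of uniformizers. Only $\mathrm N\mathfrak d\ll N$ contributes.

Each term has the form in Proposition 6, with $\alpha=\alpha_0\varpi_{\mathfrak d}\varpi_{\mathfrak e}$ and with $\beta/\varpi_{\mathfrak e}$ in place of $\beta$. For it,
$$H=\frac{N^2}{B\,(\mathrm N\mathfrak d)^2\,\mathrm N\mathfrak e}\le RQ^{2\varepsilon}.$$
Its squared $L^2$-norm in $(j,y)$ is therefore $\lessapprox N^2B^{-1}(\mathrm N\mathfrak d)^{-2}(K+K^{1/2}RB^{-1/2})$. Minkowski's inequality and (2) give (1). Thus Theorem 1 follows from Proposition 6.

## 4. The $L^4$ bound

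In §§4–6 we work with the data of Proposition 6 and write $B=|\beta|^{-1}$. Matrices act on slopes $x=u_1/u_2$ by Möbius transformations.

For $v\mid\infty$ put $\operatorname{dist}_v(x,x')=|x-x'|_v$. For finite $v$ put $\operatorname{dist}_v(x,x')=|\det(\mathbf u,\mathbf u')|_v$, where $\mathbf u,\mathbf u'$ are primitive vectors with slopes $x,x'$. This is a $GL_2(\mathcal O_v)$-invariant ultrametric on $\mathbb P^1(F_v)$, equal to $|x-x'|_v$ on $\mathcal O_v$. Let $d_v=\max(\operatorname{dist}_v,1/R_v)$.

For $v\in\Sigma$ we define a finite set $X_v$ and a probability space $\Omega_v$ of matrices.

* **If $v\mid2\infty$:** $\Omega_v$ consists of the matrices $\left(\begin{smallmatrix}a&0\\c&1\end{smallmatrix}\right)$ with $(a,c)$ in a fixed small ball about $(1,0)$, with a fixed smooth compactly supported density (constant if $v\mid2$). For $v\mid\infty$, $X_v$ is the part of $r^{-1}\mathbb Z$ or $r^{-1}\mathbb Z[i]$ in a fixed large ball. For $v\mid2$, it is a set of representatives of $\mathcal O_v/r^{-1}\mathcal O_v$.
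* **If $v\nmid2\infty$:** $\Omega_v=GL_2(\mathcal O_v)$ and $X_v=\mathbb P^1(\mathcal O_v/r^{-1}\mathcal O_v)$.

Put $E_v(h,x)=\psi_v(r\cdot hx)$, interpreted as 0 if $v$ is finite and $hx\notin\mathcal O_v$. Partition $X_v^2$ into sets $\mathcal P_v(\ell)$. At a finite place, $\mathcal P_v(\ell)$ consists of the pairs with $d_v=\ell$. At an archimedean place, it consists of the pairs with $\ell\le d_v<2\ell$, where $\ell R_v=1,2,4,\dots$.

**Lemma 7.** *The matrix $M_h(x,x')=1_{\mathcal P_v(\ell)}(x,x')E_v(h,x)\overline{E_v(h,x')}$ can be written as $M_h'+M_h''$, with both terms supported on $\mathcal P_v(\ell)$, so that:*

*(i) for all coefficients $A(x,x')$, uniformly in $v$,*
$$\int_{\Omega_v}\Big|\sum_{x,x'}A(x,x')M_h'(x,x')\Big|^2dh\ll\ell^{-1}\sum_{\mathcal P_v(\ell)}|A(x,x')|^2;$$

*(ii) each $M_h''$ has operator norm at most 2, and $M_h''=0$ if $v\mid2\infty$.*

*Proof.* If $\ell=1/R_v$, then $\#\mathcal P_v(\ell)\ll\ell^{-1}$, and we take $M'=M$. So assume $\ell>1/R_v$.

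**Case $v\mid2\infty$.** There are boundedly many such places, so constants may depend on $v$. Take $M'=M$, and let $\|\cdot\|$ be the ordinary absolute value on $F_v$.

Consider pairs $(x,x')$ and $(y,y')$ in $\mathcal P_v(\ell)$, with $\delta=x-x'$ and $\delta'=y-y'$. The corresponding entry of the Gram matrix is $\int\psi_v(r\Psi)\,dh$, where
$$\Psi(a,c)=a\,\frac{\delta(1+cy)(1+cy')-\delta'(1+cx)(1+cx')}{(1+cx)(1+cx')(1+cy)(1+cy')}.$$
Put $\Delta=\|\delta-\delta'\|+\|\delta\|\|x-y\|$. As a polynomial in $c$, the numerator has constant term $\delta-\delta'$, linear coefficient $2\delta(y-x)+O(\|\delta-\delta'\|)$, and quadratic coefficient $O(\Delta)$. Hence all derivatives of $\Psi$ are $O(\Delta)$. Its gradient has size $\asymp\Delta$ at $(1,0)$, and so throughout $\Omega_v$.

It follows that the entry is $\ll(1+\|r\|\Delta)^{-10}$. For $v\mid\infty$ this is integration by parts. For $v\mid2$ and $\|r\|\Delta$ large, the entry vanishes: on balls of a suitable radius $\asymp(\|r\|\Delta)^{-1/2}$, the integrand is a constant times a nontrivial additive character.

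Summing first over $y'$ and then over $y$, each row sum is $\ll1+|\delta|_v^{-1}\ll\ell^{-1}$. Schur's test gives (i).

**Case $v\nmid2\infty$.** Drop the index $v$, and write $R_v=q^k$ and $\ell=q^{m-k}$ with $1\le m\le k$. Then $\#\mathcal P(\ell)\le2q^{k+m}$. On the support of $M_h$, the quantity
$$t_h(x,x')=\varpi^mr(hx-hx')=\frac{\varpi^mr\det(\mathbf u,\mathbf u')\det h}{(h\mathbf u)_2(h\mathbf u')_2}\tag{3}$$
is a unit, well defined modulo $\mathfrak p^m$. Expand in the characters $\sigma$ of $(\mathcal O/\mathfrak p^m)^\times$:
$$M_h=\psi(\varpi^{-m}t_h)=\sum_\sigma G(\sigma)\sigma(t_h),$$
with $\sigma(t_h)=0$ off the support. By the evaluation of Gauss sums, $|G(\sigma)|\le2q^{-m/2}$ for primitive $\sigma$. For imprimitive $\sigma$ we have $G(\sigma)=0$, except that $|G(1)|\le2/q$ when $m=1$.

Define $T_\sigma:\ell^2(\mathcal P(\ell))\to L^2(\Omega)$ by $T_\sigma A(h)=\sum A(x,x')\sigma(t_h(x,x'))$. Its squared Hilbert–Schmidt norm is at most $2q^{k+m}$. It is $GL_2(\mathcal O)$-equivariant. By (3), its image lies in
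$$I_\sigma=\Big\{\phi:GL_2(\mathcal O/\mathfrak p^m)\to\mathbb C:\ \phi\big(\left(\begin{smallmatrix}a&b\\0&d\end{smallmatrix}\right)h\big)=\sigma(a/d)\phi(h)\Big\}.$$
These spaces are mutually orthogonal and have dimension at least $q^m$.

We find the intertwiners between $I_\sigma$ and $I_{\sigma'}$, for primitive $\sigma,\sigma'$, by Mackey's theorem. The double cosets of the triangular group are represented by $n_i=\left(\begin{smallmatrix}1&0\\\varpi^i&1\end{smallmatrix}\right)$ with $0\le i\le m$, and each supports at most one intertwiner up to scalars.

* The coset $i=m$ is that of the identity, and requires $\sigma'=\sigma$.
* The coset $i=0$ is that of the Weyl element, and requires $\sigma'=\sigma^{-1}$.
* Let $0<i<m$ and $s\in1+\mathfrak p^{m-1}$, and put $b=(1-s)\varpi^{-i}$. Modulo $\mathfrak p^m$, the matrix $n_i$ commutes with $\operatorname{diag}(s,1)$ and conjugates $\left(\begin{smallmatrix}1&b\\0&s\end{smallmatrix}\right)$ to $\left(\begin{smallmatrix}s&b\\0&1\end{smallmatrix}\right)$. An intertwiner on this coset forces $\sigma(s)=\sigma'(s)=\sigma(s)^{-1}$. Since $s$ has odd order, $\sigma(s)=1$, contradicting primitivity.

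Now let $\sigma,\sigma'$ be primitive and not quadratic. Then $T_\sigma T_{\sigma'}^*=0$ unless $\sigma'=\sigma^{\pm1}$, and $T_\sigma T_\sigma^*$ is scalar on $I_\sigma$. Taking traces gives $\|T_\sigma\|^2\le2q^{k+m}/q^m$. Summing over these characters, we obtain
$$\Big\|\sum_\sigma G(\sigma)T_\sigma\Big\|^2\le2\max_\sigma|G(\sigma)|^2\|T_\sigma\|^2\ll q^{k-m}=\ell^{-1}.$$

Further terms occur only for $m=1$. The trivial character contributes squared norm $\ll q^{-2}q^{k+1}=\ell^{-1}$, and we include it in $M'$. The term of the quadratic character $\sigma$ is $M''$. In the coordinate $hx$, this matrix is block diagonal, with nonzero blocks $\pm G(\sigma)(\sigma(z-z'))_{z,z'\in\mathbb F_q}$. Their norm is $|G(\sigma)|\sqrt q\le2$. ∎

**Lemma 8.** *(a) The sum $\Theta_W(g)$ has $O(1+|\det g|)$ nonzero terms.*

*(b) Let $H\ge1$ and $\mathcal G=\{g\in GL_2(F)\backslash GL_2(\mathbb A):|\det g|\asymp H\}$. For some fixed $A$,*
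$$\|\Theta_W\|_{L^4(\mathcal G)}\lessapprox\|W\|_{C^A}H^{1/2}(1+H/R).$$

*Proof.* Let $\Omega=\prod_{v\in\Sigma}\Omega_v$ and $X=\prod_{v\in\Sigma}X_v$. Fix $g$, and let $\mathcal U$ be the set of $\mathbf u\in g^{-1}F^2$ with $f_W(h\mathbf u)\ne0$ for some $h\in\Omega$. These vectors are primitive at every finite place, and $\mathbf u_\infty$ lies in a fixed compact subset of $F_\infty\times F_\infty^\times$.

Proportional vectors in $\mathcal U$ differ by a unit of bounded size, so each slope occurs $O(1)$ times. For non-proportional vectors we have $\det(\mathbf u,\mathbf u')\in F^\times/\det g$. The product formula then shows that their slopes satisfy
$$\prod_{v\in\Sigma}\operatorname{dist}_v(x,x')\gg|\det g|^{-1}.$$
By Lemma 5(a), a box of volume $V$ contains the slopes of $O(1+V|\det g|)$ vectors of $\mathcal U$. This proves (a).

The set $\mathcal G$ has volume $O(1)$, because $GL_2(F)\backslash GL_2(\mathbb A)^1$ has finite volume. The same holds for $\mathcal G\Omega$. So for (b) it suffices to bound the $L^4(\Omega)$-norm of $h\mapsto\Theta_W(gh^{-1})$, uniformly for $|\det g|\asymp H$.

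Round the slope $x$ of each $\mathbf u\in\mathcal U$ to a nearest point $\tilde x\in X$. Split $\mathcal U$ into $O(1+H/R)$ sets on which $\mathbf u\mapsto\tilde x$ is injective. With $E=\prod E_v$ we have
$$f_W(h\mathbf u)=W(h\mathbf u_\infty)\,\psi_\infty\big(r(hx-h\tilde x)\big)\,E(h,\tilde x).$$
The product of the first two factors depends only on $h_\infty$, and its derivatives up to order $A$ are $\ll\|W\|_{C^A}$. Multiply it by a fixed cutoff equal to 1 on $\Omega_\infty$, and expand it in a Fourier series. By Minkowski's inequality it now suffices to show
$$\int_\Omega\Big|\sum_{x\in\mathcal X}a_xE(h,x)\Big|^4dh\lessapprox H^2\tag{4}$$
whenever $|a_x|\le1$ and $\mathcal X\subset X$ has the following properties:

* $\#\mathcal X\ll H$;
* distinct points of $\mathcal X$ satisfy $\prod_vd_v(x,x')\gg1/H$;
* for $x\in\mathcal X$, there are $O(1+H\prod\ell_v)$ points $x'\in\mathcal X$ with $d_v(x,x')\le\ell_v$ for all $v$.

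Expand $|\sum a_xE(h,x)|^2$, and split the pairs $(x,x')$ among the $\lessapprox1$ sets $\prod_v\mathcal P_v(\ell_v)$. We claim that each piece has squared $L^2$-norm $\lessapprox H^2$.

Put $\ell=\prod\ell_v$. If $H\ell$ is smaller than a suitable constant, then only $x=x'$ occurs, and the piece is $O(H)$ pointwise.

So suppose $H\ell\gg1$. Write each local matrix as $M'+M''$, and consider the term that uses $M''$ exactly at the places of a set $\Sigma''$. These places are finite, so
$$\ell':=\prod_{v\notin\Sigma''}\ell_v\ge\ell.$$
Let $n(y)$ be the number of points of $\mathcal X$ above $y\in\prod_{v\notin\Sigma''}X_v$. Fix $h_v$ for $v\in\Sigma''$ and sum over the coordinates at those places. By Lemma 7(ii), the resulting coefficients satisfy
$$|A(y,y')|^2\le4^{|\Sigma''|}n(y)n(y').$$
Operator norms multiply under tensor products. So Lemma 7(i) bounds the mean square of our term over the remaining $h_v$ by
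$$\lessapprox\frac1{\ell'}\sum_{(y,y')\in\prod_{v\notin\Sigma''}\mathcal P_v(\ell_v)}n(y)n(y')\ll\frac{H(1+H\ell')}{\ell'}\ll H^2.$$
There are $\lessapprox1$ sets $\Sigma''$, and (4) follows. ∎

## 5. The lattice point count

Let $J$ be the set of $h\in GL_2(F_\infty)\times\prod_{v<\infty}GL_2(\mathcal O_v)$ such that $h_\infty$ lies in a fixed small neighbourhood of the identity and
$$h_{21}\preceq1/r,\qquad h_{11}-h_{22}\preceq1/r.\tag{5}$$
At a finite place these conditions define a subgroup of index at most $R_v^2$. Hence $\operatorname{vol}J\gg R^{-2}$. Elements of $JJ^{-1}$ also satisfy (5), with larger archimedean constants. In particular they satisfy
$$h_{22}^2/\det h-1\preceq1/r.\tag{6}$$

**Lemma 9.** *We have*
$$\mathcal N:=\sum_{j,k}\sum_{\gamma\in GL_2(F)}\operatorname{meas}\{(y,y')\in Y^2:g_{j,y}^{-1}\gamma g_{k,y'}\in JJ^{-1}\}\lessapprox\frac KB+\frac{K^2}{R^2}.$$

*Proof.* Suppose $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ contributes, and put $e=\det\gamma$. Then $\gamma\in GL_2(\mathcal O_S)$, where $\mathcal O_S$ is the ring of $S$-integers. With $p=ay'+b$ and $t=cy'+d$, the $S$-component of $h=g_{j,y}^{-1}\gamma g_{k,y'}$ is
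$$h=\begin{pmatrix}\dfrac{\eta_jy'}{\eta_ky}(a-cy)&\dfrac{\eta_j}{\beta y}(p-yt)\\[2mm]\beta cy'/\eta_k&t\end{pmatrix},\qquad\det h=\frac{e\,\eta_jy'}{\eta_ky}.$$
So $e$ is a unit of bounded size and takes $O(1)$ values. Put $l=1/(\beta r)$, so that $1\preceq l$ and $|l|=B/R$. Then
$$a-cy\preceq1,\qquad t\preceq1,\qquad p-yt\preceq\beta,\qquad p\preceq1,\qquad c\preceq l.\tag{7}$$
It follows that $a,b,c,d\preceq l$.

For given $\gamma$ and $y'$, the admissible $y$ have measure $\ll1/B$. Indeed, at an archimedean place, or where $t$ is a unit, we have $y-p/t\preceq\beta$. At any other place $h_{21}$ is a unit, so $|c|_v=|\beta|_v^{-1}$ and $y-a/c\preceq\beta$.

Put $\rho_\gamma(y')=pt/(ey')$. By (6) and (7),
$$\rho_\gamma(y')-\frac{\eta_j}{\eta_k}=\frac{(p-yt)t}{ey'}+\frac{\eta_j}{\eta_k}\Big(\frac{t^2}{\det h}-1\Big)\preceq\frac1r.$$
Let $\mathcal A(\rho)$ be the number of pairs $(j,k)$ with $\rho-\eta_j/\eta_k\preceq1/r$. We have shown that
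$$\mathcal N\ll\frac1B\sum_\gamma\int_Y\mathcal A(\rho_\gamma(y))\,dy,\tag{8}$$
where the sum runs over the contributing $\gamma$. The function $\mathcal A$ is supported on $\rho\preceq1$, and
$$\mathcal A(\rho)\ll K,\qquad\int_{F_S}\mathcal A(\rho)|\rho|^{-1/2}d\rho\lessapprox K^2/R.\tag{9}$$
The first bound is the separation of the $\eta_j$. The second holds because, for each pair $(j,k)$, each local integral is $\ll1/R_v$.

If an entry of $\gamma$ vanishes, then (7) shows that all entries are $\preceq1$. There are $O(1)$ such matrices, and they contribute $O(K)$ to the sum in (8).

For the other matrices, divide the top row by $e$. This does not change $\rho_\gamma$, so we may assume $ad-bc=1$. Put $\tau=bc$. Then $\tau\in\mathcal O_S\setminus\{0,-1\}$ and $\tau\preceq l^2$. Nonzero $S$-integers have $|\cdot|\ge1$ in $F_S$, so by Lemma 5(a) there are $O(|l|^2)$ values of $\tau$.

Each $\tau$ arises from $\lessapprox1$ matrices. To see this, let $\mathfrak l$ be the integral ideal generated by the finite part of $1/l$. The integral ideal $b\mathfrak l$ divides $\tau\mathfrak l^2$, whose norm is $\ll Q^2$. Each principal ideal $(b)$ that occurs has $O((\log2Q)^n)$ generators $\preceq l$. The same argument applies to $ad=1+\tau$.

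Now $\rho=\rho_\gamma(y)=acy+ad+bc+bd/y$, and direct computation gives
$$\Delta:=\big(y\rho_\gamma'(y)\big)^2=(acy-bd/y)^2=(\rho-1)^2-4\rho\tau.\tag{10}$$
We split the integral in (8) according to the size of $|\Delta|=\prod_{v\in S}|\Delta|_v$.

**The range $|\Delta|<1$.** At each $v$, factor $acy^2-bd=ac(y-z)(y+z)$ over $\overline{F_v}$. One of the last two factors has absolute value $\gg|z|_v$, so
$$|acy^2-bd|_v\gg|abcd|_v^{1/2}\min_\pm|y\pm z|_v.$$
The set of $y\in F_v$ with $|y\pm z|_v\le\delta$ has measure $O(\delta)$, uniformly in $v$ and $z$. Multiplying the resulting local integrals gives
$$\operatorname{meas}\{y\in Y:|\Delta|<1\}\le\int_Y|\Delta|^{-(1-\varepsilon)/2}dy\lessapprox|\tau(1+\tau)|^{-(1-\varepsilon)/2}\lessapprox\frac1{|\tau|}+\frac1{|1+\tau|}.$$
By Lemma 5(b), the sum of this over $\tau$ is $\lessapprox1$. By (9), this range contributes $\lessapprox K$ to the sum in (8).

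**The range $|\Delta|\ge1$.** At each place the map $y\mapsto\rho$ is at most two-to-one, with Jacobian $|\Delta|_v^{1/2}/|y|_v$. So this range contributes
$$\lessapprox\int\mathcal A(\rho)\sum_{\tau:\,|\Delta|\ge1}|\Delta|^{-1/2}d\rho.$$
For fixed $\rho\in F_S^\times$, (10) shows that the values of $\Delta$ are $\preceq l^2$, and that their differences have $|\cdot|\ge|4\rho|\ge|\rho|$. Lemma 5(b) gives $\sum|\Delta|^{-1}\lessapprox|\rho|^{-1}$. By Cauchy's inequality the inner sum is $\lessapprox|l|\,|\rho|^{-1/2}$. By (9), this range contributes $\lessapprox|l|K^2/R=BK^2/R^2$.

Inserting these bounds in (8) proves the lemma. ∎

## 6. Proof of Proposition 6

**The case $H<1$.** By Lemma 8(a), each theta series has $O(1)$ terms. So it suffices to show, for each $j$, that the number of terms has integral $\lessapprox H$ over $y\in Y$.

Suppose $\mathbf m$ contributes. Then $m_2\ne0$, and $\mathbf m/\alpha$ is bounded at infinity and integral at the finite places. Let $\mathfrak c$ be the ideal generated by the coordinates of $\mathbf m/\alpha$. Since $g_{j,y}^{-1}\mathbf m$ is primitive, $\mathfrak c$ divides the ideal generated by $\beta$.

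For given $\mathfrak c$, each coordinate of $\mathbf m$ takes $O(1+|\alpha|/\mathrm N\mathfrak c)$ values. Moreover $|\alpha|/\mathrm N\mathfrak c\gg1$, by the product formula for $m_2$. For given $\mathbf m$, the condition $(m_1-ym_2)/\alpha\preceq\beta$ restricts $y$ to a set of measure $\ll\mathrm N\mathfrak c/B$. The integral is therefore
$$\ll\sum_{\mathfrak c}\frac{|\alpha|^2}{(\mathrm N\mathfrak c)^2}\cdot\frac{\mathrm N\mathfrak c}B\lessapprox H.$$

**The case $H\ge1$.** Let $h\in J$. At the finite places of $\Sigma$ it preserves $\mathcal O_v\times\mathcal O_v^\times$. At each place of $\Sigma$, for $x$ in the relevant bounded set, (5) and (6) give
$$h(x)-h(0)-x=x\Big(\frac{\det h}{h_{22}(h_{21}x+h_{22})}-1\Big)\preceq\frac1r.$$
At infinity the same bound holds for the derivatives in $x$. Hence $f_W(h\mathbf u)$ is a constant of modulus 1 times $f_{W'}(\mathbf u)$, where
$$W'(\mathbf u)=W(h\mathbf u)\,\psi_\infty\big(r(h(x)-h(0)-x)\big).$$
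This weight has bounded derivatives and support in a fixed compact set. Thus $|\Theta_W(g)|=|\Theta_{W'}(gh)|$.

Fix a cutoff $W_0\in C_c^\infty(F_\infty\times F_\infty^\times)$ equal to 1 on that set. Let $e_\mu$, for $\mu\in\mathbb Z^{2n}$, be the Fourier basis of a fixed cube containing its support. For a large fixed $A'$ put
$$\Theta^*=\sum_\mu(1+\|\mu\|)^{-A'}|\Theta_{W_0e_\mu}|.$$
Expanding $W'$ in a Fourier series gives
$$|\Theta_{W_{j,y}}(g_{j,y})|\ll\Theta^*(g_{j,y}h)\qquad\text{for all }h\in J.$$
By Lemma 8(b), $\|\Theta^*\|_{L^4(\mathcal G)}^2\lessapprox H(1+H/R)^2$.

Define
$$\nu(g)=\frac1{\operatorname{vol}J}\sum_j\int_Y\sum_{\gamma\in GL_2(F)}1_J(g_{j,y}^{-1}\gamma g)\,dy.$$
It is supported in $\mathcal G$. Unfolding one factor of $\nu^2$ and applying Lemma 9, we get
$$\|\nu\|_2^2\le\frac{\mathcal N}{\operatorname{vol}J}\lessapprox K^2+\frac{KR^2}B.$$
Finally, average over $h\in J$, fold, and apply Cauchy's inequality:
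$$\sum_j\int_Y|\Theta_{W_{j,y}}(g_{j,y})|^2dy\ll\int_{\mathcal G}(\Theta^*)^2\nu\le\|\Theta^*\|_4^2\|\nu\|_2\lessapprox H(1+H/R)^2\big(K+K^{1/2}RB^{-1/2}\big).$$
This proves Proposition 6, and with it Theorem 1. ∎

## 7. Proofs of the corollaries

**Corollary 2.** Apply Theorem 1 with $K=1$ and $Q_v=\max(B_v,C(\chi_v))\le B_v^{3/2}$. Then $QB^{-1/2}\le B$. Nelson's archimedean conductors differ from ours by bounded factors, which we absorb by first multiplying each archimedean $B_v$ by a constant. ∎

**Corollary 3.** We may assume $Q_v\ge4$ at infinity. Call a scale $\mathbf B$ admissible if $B_v\le Q_v\le B_v^2$ for all $v$. The least admissible value $B_0$ of $B$ satisfies $B_0^2\le PQ$. For each $x\in[B_0,Q]$ there is an admissible $B\in[x/P,x]$.

Theorem 1 with $K=1$ and $\mathbf B=\mathbf Q$ bounds the fourth moment over $\mathcal F(1,\mathbf Q)$ by $O(Q^{1+\varepsilon})$. Choose $A\ll Q^\varepsilon$ at least as large as the factor $O(Q^\varepsilon)$ in Theorem 1. By the convexity bound we may also assume $|L(\frac12,\omega)|^4\le AQ$ on $\mathcal F(1,\mathbf Q)$.

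The characters with $|L(\frac12,\omega)|^4\le2AB_0$ contribute $\lessapprox B_0^2Q\le PQ^2$ to the twelfth moment.

Split the others into $O(\log2Q)$ sets on which $V\le|L(\frac12,\omega)|<2V$, with $V^4\ge2AB_0$. In one such set choose a maximal collection $\omega_1,\dots,\omega_K$ that is 1-separated on each line. The set then has measure at most $2K$.

The segments $\{\omega_j|\cdot|^{iu}:|u|<\frac12\}$ are disjoint, and $L^*\ge V$ on them. They lie in $\bigcup_j\mathcal F(\omega_j,\mathbf B)$ for every admissible $\mathbf B$, since $B_v\ge2$ at infinity. Hence
$$KV^4\le A\big(KB+K^{1/2}QB^{-1/2}\big).$$
Choose $B\in[V^4/(2AP),\,V^4/(2A)]$. The first term on the right is then absorbed by the left side, and we get $KV^{12}\le8A^3PQ^2$. Summing over $V$ finishes the proof. ∎

**Corollary 4.** Let $T^{1/2}\le G\le T$. At the archimedean places take $Q_v=5T^{[F_v:\mathbb R]}$ and $B_v=5G^{[F_v:\mathbb R]}$, and at the finite places take $Q_v=B_v=1$. The segment $\{|\cdot|^{it}:0\le t\le T\}$ is covered by $O(T/G)$ families $\mathcal F(|\cdot|^{it_j},\mathbf B)$ with $0\le t_j\le T$. Theorem 1 gives
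$$\int_0^T|\zeta_F(\tfrac12+it)|^4dt\ll T^\varepsilon\big(TG^{n-1}+T^{n+1/2}G^{-(n+1)/2}\big).$$
Take $G=T^{(2n-1)/(3n-1)}$. ∎
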